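\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\co}{\mathcal O}
\newcommand{\ca}{\mathcal A}
\newcommand{\cf}{\mathcal F}
\newcommand{\ci}{\mathcal I}
\newcommand{\cj}{\mathcal J}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\cq}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\br}{\boldsymbol r}

\title{Cohen-Macaulay Reduction for Maps of Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

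\begin{document}

\begin{abstract}
Let $f:X\to S$ be a map of finite type, with $S$ an integral Noetherian
scheme. We show that $f$ becomes flat with Cohen-Macaulay fibers after
blowing up $S$ and then blowing up the strict transform of $X$ away from the
locus where $f$ is already Cohen-Macaulay. In particular, a separated
Cohen-Macaulay map has a Cohen-Macaulay compactification over a blow-up of
its base. If the generic fiber is geometrically reduced and Cohen-Macaulay,
then after an alteration of $S$ all fibers can be made geometrically reduced
and Cohen-Macaulay, without modifying the generic fiber. This is a weak form
of semistable reduction in every dimension and characteristic. For projective
families over a variety or a local ring we prove a similar theorem with
Gorenstein fibers. No excellence hypothesis is needed.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck Duality takes its classical form for Cohen-Macaulay maps. For
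such a map $f$ the relative dualizing complex is a single sheaf $\omega_f$,
flat over the base, and by the theorems of Conrad \cite{conrad} and Sastry
\cite{sastry} this sheaf commutes with arbitrary base change. The purpose of
this paper is to show that, birationally, every map is of this kind.

All schemes are Noetherian. Throughout, $S$ is an integral scheme with generic
point $\eta$, and $f:X\to S$ is of finite type. We say that $f$ is
\emph{Cohen-Macaulay} at $x$ if it is flat at $x$ and its fiber is
Cohen-Macaulay at $x$. If the fiber is also geometrically reduced at $x$, we
say that $f$ is \emph{reduced Cohen-Macaulay} at $x$. Both conditions are open
\cite[12.1.1]{ega} and stable under base change. For a dominant map $S'\to S$
of integral schemes, the \emph{strict transform} of $X$ is the schematic
closure of the generic fiber in $X_{S'}=X\times_SS'$. An \emph{alteration} is
a projective, surjective, generically \'etale map of integral schemes.

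\subsection{The Problem:}
The main obstacle in \cite{sastry} is that compactifying a Cohen-Macaulay map
destroys the Cohen-Macaulay property. The same difficulty arises whenever a
family of varieties has to be extended across the boundary of its parameter
space. Three questions suggest themselves.
\begin{enumerate}
\item[(a)] Raynaud and Gruson \cite{RG} make $f$ flat by blowing up. Can one
make $f$ Cohen-Macaulay by blowing up, without touching the locus where it is
so already?
\item[(b)] If $S$ may be altered, can the fibers be made reduced as well as
Cohen-Macaulay?
\item[(c)] If $S$ may be altered, can $\omega_f$ be made invertible?
\end{enumerate}
The answer to (a) is yes. The answer to (b) is yes when the generic fiber has
the required properties. We answer (c) affirmatively for projective families
over a variety or a local ring whose generic fiber is geometrically reduced
and Gorenstein.

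Here is what was known. Macaulayfication of a single scheme was begun by
Faltings \cite{faltings} and achieved by Kawasaki \cite{kawasaki}. Another
method, modeled on de Jong's, is in H{\o}nsen \cite[\S4.1]{honsen}.
\v{C}esnavi\v{c}ius \cite{ces} showed how to preserve the Cohen-Macaulay
locus, and this settles (a) when $S$ is regular of dimension at most one. Over
larger bases one cannot simply alternate his theorem with flattening, since
each operation can undo the other.

Question (b) presents a similar difficulty, already over a discrete valuation
ring. The reduced fiber theorem of Bosch, L\"utkebohmert and Raynaud
\cite{BLR} normalizes after a ramified base change, which can lose depth,
while Kawasaki's blow-ups create multiple components. Normal Macaulayfications
were constructed by Brodmann \cite{brodmann} in special cases, and recently by
MacBrough \cite{macbrough} over infinite fields and discrete valuation rings
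of mixed characteristic. But a normal total space may have non-reduced fibers.
In characteristic zero much more is available after an alteration, through the
weak semistable reduction of Abramovich and Karu \cite{AK}. In arbitrary
characteristic de Jong's method \cite{dJ} gives very good fibers, at the price
of replacing the generic fiber by a generically finite cover.

\section{The Main Results}

\subsection{Blowing up the base:}

\begin{thm}\label{thm:A}
Let $U\subset X$ be the open set on which $f$ is Cohen-Macaulay. There exist
\begin{itemize}
\item a blow-up $S'\to S$ along a non-zero ideal, with center in the closure
of $f(X\setminus U)$, and
\item a blow-up $X'$ of the strict transform of $X$, with center disjoint from
$U_{S'}$,
\end{itemize}
such that $X'\to S'$ is Cohen-Macaulay.
\end{thm}

Applying this to a Nagata compactification in which $X$ is schematically
dense, we obtain:

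\begin{cor}\label{cor:compact}
Let $f$ be separated and Cohen-Macaulay. For some blow-up $S'\to S$ along a
non-zero ideal, $X_{S'}$ is a dense open subscheme of a scheme which is proper
and Cohen-Macaulay over $S'$.
\end{cor}

\begin{rem}
The blow-up of the base is needed even when $S$ is smooth. Let $Y$ be a normal
affine cone over an abelian surface. It is Cohen-Macaulay exactly off its
vertex $o$. Choose a finite surjection $Y\to S=\mathbb A^3$ and put
$X=Y\setminus\{o\}$. Then $X\to S$ is Cohen-Macaulay. A proper Cohen-Macaulay
map $\bar X\to S$ containing $X$ densely would be finite and flat, and $Y$
would be the normalization of $\bar X$. So $\bar X\setminus X$ would be one
point, and $\bar X$ would be normal by Serre's criterion. This gives
$\bar X=Y$, a contradiction.
\end{rem}

\subsection{Altering the base:}

\begin{thm}\label{thm:B}
Suppose $X_\eta$ is geometrically reduced and Cohen-Macaulay, and let
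$U\subset X$ be the open set on which $f$ is reduced Cohen-Macaulay. There
exist an alteration $S'\to S$ and a projective map $X'\to X_{S'}$, which is an
isomorphism over $U_{S'}$, such that $X'\to S'$ is reduced Cohen-Macaulay.
\end{thm}

\begin{thm}\label{thm:C}
Let $S$ be the spectrum of a local domain, or a separated variety over a
field. Suppose $f$ is projective, and is flat with geometrically reduced
Gorenstein fibers over a dense open set $S^\circ\subset S$. There exist an
alteration $S'\to S$ and a projective map $X'\to X_{S'}$, which is an
isomorphism over $S^\circ$, such that $X'\to S'$ is flat with Gorenstein
fibers.
\end{thm}

In both theorems $X'$ is flat over $S'$, so its generic fiber is dense. Thus
$X'$ is a birational model of the strict transform. By the valuative criterion
of properness, applied to $S'\to S$, we get:

\begin{cor}
Let $V$ be a discrete valuation ring with fraction field $K$, and let $X_K$ be
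a smooth projective $K$--scheme. There exist a finite separable extension
$K'/K$ and a discrete valuation ring $V'$ of $K'$ dominating $V$, such that
$X_{K'}$ has a flat projective $V'$--model whose special fiber is
geometrically reduced and Cohen-Macaulay.
\end{cor}

\begin{rem}
These results stop short of semistable reduction. We do not obtain toroidal
models, and we do not prove that the fibers can be made reduced and Gorenstein
at the same time.
\end{rem}

\section{Main Ideas}

The fibers of a flat map can be examined after base change to discrete
valuation rings. Over one such ring, Kawasaki's theorem says what to blow up,
in terms of annihilators of local cohomology. Our first task is to find
\emph{one} center that works over all these rings at once. The schemes whose
local cohomology matters are far from flat, but their \emph{ideals} can be
flattened, and this is enough to make the annihilators uniform.

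To keep the fibers reduced we choose one parameter more than we blow up. The
spare parameter leaves enough room to put the center in general position. The
resulting blow-up need not be Cohen-Macaulay, but the finite modification
supplied by the reduced fiber theorem is.

\subsection{Three known theorems:}
Let $(R,\fm)$ be a quotient of a regular local ring, and $M$ a non-zero
equidimensional finite $R$--module. Put
$$
\fa(M)=\prod_{i<\dim M}\Ann H^i_\fm(M).
$$
This is the unit ideal exactly when $M$ is Cohen-Macaulay. A sequence
$\br=(r_1,\dots,r_j)$ in $\fm$ is \emph{CM-secant} for $M$ if it is part of a
system of parameters of $M$, and $r_i\in\fa(M/(r_1,\dots,r_{i-1})M)$ for every
$i$. Let $\Bl_{\br}(M)$ be the pull-back of $M$ to the blow-up of
$\prod_{i=1}^j(r_1,\dots,r_i)$, modulo sections supported on the exceptional
divisor.

\begin{thm}[Kawasaki {\cite[Theorem 4.1]{kawasaki}}, in the form given in
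{\cite[\S3]{ces}}]\label{thm:K}
If $\br$ is CM-secant for $M$ and $M/\br M$ is Cohen-Macaulay, then
$\Bl_{\br}(M)$ is Cohen-Macaulay.
\end{thm}

When $M$ is Cohen-Macaulay, this applies to any part of a system of
parameters.

\begin{thm}[Flattening {\cite[I, 5.2.2]{RG}}]\label{thm:F}
Let $\cf$ be a coherent sheaf on $X$ which is flat over a dense open set
$S^\circ\subset S$. There is a blow-up $S'\to S$, with center outside
$S^\circ$, such that $\cf_{S'}$ modulo its $\co_{S'}$--torsion is flat over
$S'$.
\end{thm}

\begin{thm}[Reduced fibers {\cite[Theorem $2.1'$]{BLR}}, in the form given in
{\cite[Theorem 3.5.5]{temkin}}]\label{thm:R}
Suppose $X_\eta$ is geometrically reduced and schematically dense in $X$.
There exist an alteration $S'\to S$ and a finite map $X'\to X_{S'}$, which is
an isomorphism on generic fibers, such that $X'\to S'$ is flat with
geometrically reduced fibers.
\end{thm}

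Here Chow's lemma has been used to make the alteration projective.

\begin{rem}\label{rmk:dvr}
Every non-generic point of an integral scheme $T$ is the image of the closed
point under a dominant map $\spec V\to T$, with $V$ a discrete valuation ring
\cite[054F]{stacks}. We always write $\pi$ for a uniformizer of $V$. We note
two consequences.

First, if a flat map of finite type to $T$ has generic fiber of pure dimension
$d$, then all its fibers have pure dimension $d$, since this is true over $V$.

Second, the finite map in Theorem \ref{thm:R} is an isomorphism over any open
subset of $X$ on which $f$ is already flat with geometrically reduced fibers.
Indeed, a flat $V$--algebra $C$ with $C/\pi C$ reduced is integrally closed in
$C[1/\pi]$. So over this open set the map is an isomorphism on every fiber,
and its source is flat.
\end{rem}

\subsection{Two key propositions:}\label{ss:key}
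We consider the following local situation.
\begin{itemize}
\item $A$ is a local domain, not a field, with closed point $s$.
\item $T$ is an integral scheme, projective and dominant over $\spec A$.
\item $h:X\to T$ is flat and quasi-projective, with fibers of pure dimension
$d$.
\item $D$ is an effective Cartier divisor on $X$, supported in $X_s$, and $h$
is Cohen-Macaulay outside $D$.
\end{itemize}
Here $T_s$ and $X_s$ are the fibers over $s$. A \emph{test ring} for $T$ is a
discrete valuation ring $V$ with a dominant map $\spec V\to T$ which sends the
closed point into $T_s$.

\begin{prop}\label{prop:A}
There exist a blow-up $T'\to T$ with center supported in $T_s$, and a coherent
ideal $\cj$ on $X_{T'}$ with the same zero set as $D_{T'}$, such that the
special fiber of $\Bl_\cj(X_V)$ is Cohen-Macaulay for every test ring $V$ for
$T'$.
\end{prop}

\begin{prop}\label{prop:B}
Suppose the fibers of $h$ are geometrically reduced. There exist an alteration
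$T'\to T$ and a coherent ideal $\cj$ on $X_{T'}$, with the same zero set as
$D_{T'}$, having the following property. Let $V$ be a test ring for $T'$, and
let $Y^\dagger\to\Bl_\cj(X_V)$ be a finite map which is an isomorphism on
generic fibers. If $Y^\dagger$ is flat over $V$ with reduced special fiber,
then that fiber is Cohen-Macaulay.
\end{prop}

These are proved in sections \ref{s:secant} and \ref{s:reduced}. We first
deduce the two main theorems from them.

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}:}
We treat both at once. The word \emph{good} will mean Cohen-Macaulay in the
first case and reduced Cohen-Macaulay in the second.

Replace $X$ by the schematic closure of $X_\eta$. Then $U$ is dense, and it is
a disjoint union of open sets of pure relative dimension \cite[02NM]{stacks}.
A blow-up with center outside $U$ separates their closures
\cite[080P]{stacks}. Good maps remain good after base change, so the pieces
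may be treated one after another. Thus we may assume that $X_\eta$ has pure
dimension $d$.

By \cite[Theorem 5.3]{ces}, an equidimensional scheme of finite type over a
field has a Cohen-Macaulay blow-up with center outside its Cohen-Macaulay
locus. In the first case we blow up the closure in $X$ of such a center for
$X_\eta$, and enlarge $U$ to the new good locus. So in both cases we may
assume $X_\eta\subset U$.

Call $X_1\to S_1$ a \emph{model} if its generic fiber is schematically dense
and it satisfies the conclusions of the theorem, except possibly goodness. A
model of a model is a model. In the first case this holds because the strict
transform of a blow-up is the blow-up of the strict transform, and because a
composite of blow-ups with centers outside a given open set is again such a
blow-up \cite[080L]{stacks}.

For a model, the image in $X$ of the non-good locus is a closed set $B$
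disjoint from $U$. Choose a model with $B$ minimal. We assume $B\ne\emptyset$
and derive a contradiction.

Blow up the inverse image of $B$ in $X_1$. In the first case apply Theorem
\ref{thm:F}, with center over the closure of $f(B)$. In the second apply
Theorem \ref{thm:R}. Over $X\setminus B$ these operations are just base
changes (Remark \ref{rmk:dvr}), so $B$ does not grow. We may therefore assume
that $X_1\to S_1$ is flat, with geometrically reduced fibers in the second
case, and that the inverse image of $B$ is the support of an effective Cartier
divisor $D$. The divisor stays Cartier under these operations because it
misses the schematically dense generic fiber.

Choose $s\in f(B)$ with no proper generization in $f(B)$. Note that
$s\ne\eta$. Choose an affine open set $W\subset X$ which meets $B_s$ and lies
over an affine open subset of $S$. Put
$$
A=\co_{S,s},\qquad T=S_1\times_S\spec A,\qquad
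\mathcal X=(X_1\times_XW)\times_S\spec A .
$$
By the choice of $s$, the map $\mathcal X\to T$ and the divisor $D$ are as in
\ref{ss:key}. Let $T'$ and $\cj$ be given by Proposition \ref{prop:A} in the
first case, and by Proposition \ref{prop:B} in the second.

Extend $T'\to T$ to $S_2\to S_1$. In the first case we blow up the closure of
the center. In the second we take the closure of $T'\subset\mathbb P^n_T$ in
$\mathbb P^n_{S_1}$. Next blow up $X_1\times_{S_1}S_2$ along the schematic
closure of the subscheme defined by $\cj$. This center lies over $B$. Finally
apply Theorem \ref{thm:F}, respectively Theorem \ref{thm:R}, as before. The
result is a model $X_3\to S_3$ which is good over $X\setminus B$.

Let $y\in S_3$ lie over $s$, and let $\spec V\to S_3$ be as in Remark
\ref{rmk:dvr}, with closed point mapping to $y$. Then $V$ is a test ring for
$T'$. Let $Y^\dagger$ be the part of $(X_3)_V$ lying over $W$. It is flat over
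$V$. The map
$$
Y^\dagger\longrightarrow\Bl_\cj(\mathcal X_{T'})\times_{T'}\spec V
$$
is an isomorphism on generic fibers. It is a closed immersion in the first
case and finite in the second. By flatness it factors through the closure of
the generic fiber, which is $\Bl_\cj(\mathcal X_V)$, and in the first case
$Y^\dagger$ equals this closure. The propositions now show that the special
fiber of $Y^\dagger$ is Cohen-Macaulay.

This special fiber is obtained from the part of $(X_3)_y$ over $W$ by a field
extension. Hence $X_3\to S_3$ is good at all points over $W_s$. Since $W_s$
meets $B$, this contradicts the minimality of $B$. \qed

\begin{rem}
The Noetherian induction above, and the use below of a multiple of $D$ as the
first member of a CM-secant sequence, follow \v{C}esnavi\v{c}ius's treatment
of the absolute case \cite{ces}.
\end{rem}

\section{Uniform annihilators; general position}

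We write $Z(\cdot)$ for the zero scheme of an ideal, or of a collection of
sections of line bundles.

\subsection{Annihilators:}
Let $A$ and $T$ be as in \ref{ss:key}, and let $P$ be an open subscheme of
$\mathbb P^m_T$.

\begin{lem}\label{lem:ann}
Let $Y\subset P$ be a closed subscheme whose ideal $\ci$ is flat over $T$, and
let $1\le e\le m$. There is a coherent ideal $\fb\subset\co_P$ with the
following properties.
\begin{enumerate}
\item[(a)] For every test ring $V$ and every closed point $x$ of the special
fiber of $Y_V$, the ideal $\fb$ kills $H^i_{\fm_x}(\co_{Y_V,x})$ for $i<e$.
\item[(b)] $Z(\fb)$ is supported in $Y$, and its fibers over points of $T_s$
have dimension less than $e$.
\item[(c)] If $Y\to T$ is flat with fibers of pure dimension $e-1$, then the
support of $Z(\fb)$ is the locus where $Y\to T$ is not Cohen-Macaulay.
\end{enumerate}
\end{lem}

\begin{proof}
Put $c=m+1-e\ge1$. Resolve $\ci$ by vector bundles on $P$, and let $\cq$ be
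the $(c-1)$--th syzygy, so that $\cq=\ci$ if $c=1$. Then $\cq$ is flat over
$T$, and the resolution stays exact after any base change. For a test ring
$V$, the map $\ci_V\to\co_{P_V}$ is injective, since its source is $V$--flat
and it is injective on the generic fiber. Hence $\cq_V$ is a $c$--th syzygy of
$\co_{Y_V}$.

Let $\fb$ be the annihilator of the cokernel of
$\cq^\vee\otimes\cq\to\mathcal End(\cq)$. Its zero set is the locus where
$\cq$ is not free, and this lies in $Y$. Since $\cq$ is flat over $T$, its
freeness at a point can be tested on the fiber.

(a) Locally, multiplication on $\cq$ by a section of $\fb$ factors through a
finite free module. This persists after base change. So for $l\ge1$ the ideal
$\fb$ kills
$$
\mathcal Ext^l(\cq_V,\co_{P_V})=\mathcal Ext^{c+l}(\co_{Y_V},\co_{P_V}).
$$
Now apply local duality over $\co_{P_V,x}$, which is regular of dimension
$m+1$.

(b) Let $y\in T_s$, and choose a test ring $V$ centered at $y$. Suppose
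$Z(\fb)_y$ has dimension $\delta\ge0$. Then $\cq_V$ fails to be free at a
point $p$ of the special fiber whose closure has dimension $\delta$. The ring
$\co_{P_V,p}$ is regular of dimension $m+1-\delta$, and it has a non-free
$c$--th syzygy. Therefore $m+1-\delta>c$, that is, $\delta<e$.

(c) Here $\cq_y$ is a $c$--th syzygy of $\co_{Y_y}$ for every $y\in T$, and
$Y_y$ has pure codimension $c$ in $P_y$. The assertion follows from the
Auslander--Buchsbaum formula.
\end{proof}

\begin{rem}\label{rmk:vertical}
The hypothesis on $\ci$ holds if $Y$ is flat over $T$. It can also be arranged
when $Y$ is supported over $T_s$. Indeed, $\ci$ is then flat over
$T\setminus T_s$. For any blow-up $T'\to T$ with center in $T_s$, the quotient
of $\ci_{T'}$ by its torsion is $\ci\co_{P_{T'}}$, the ideal of $Y_{T'}$. By
Theorem \ref{thm:F} this is flat for a suitable $T'$.
\end{rem}

\subsection{General position:}
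We need hypersurfaces which are general on all fibers at once. Results of this
type over affine bases are in \cite{GLL}. The version we need has a short
direct proof.

In this subsection $A$ is any local ring, possibly a field, with closed point
$s$ and residue field $k$. Let $X\to T$ be a map of quasi-projective
$A$--schemes, and let $L=\co_X(1)$ for an embedding of $X$ in a projective
space over $A$. Let $\cf$ be a coherent sheaf on $X$ which is invertible on an
open set $X^0$. Suppose we are given
\begin{itemize}
\item a subscheme $\Sigma\subset X^0_s$ whose fibers over $T_s$ have dimension
at most $e$, where $e\ge1$, and
\item a subscheme $\Omega\subset X^0_s$, possibly empty, which is smooth of
pure relative dimension over $T_s$.
\end{itemize}

\begin{lem}\label{lem:general}
After base change to a finite \'etale local $A$--algebra $A'$, there is a
section $r$ of $\cf\otimes L^\nu$, for some $\nu$, such that
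\begin{enumerate}
\item[(a)] the fibers of $\Sigma\cap Z(r)$ over $T_s$ have dimension less than
$e$;
\item[(b)] on each geometric fiber of $\Omega\to T_s$, the section $r$
vanishes to order at least $2$ at only finitely many points.
\end{enumerate}
If $\cf$ is an ideal which equals $\co_X$ on $X^0$, then {\rm(a)} alone can be
achieved with $A'=A$.
\end{lem}

\begin{proof}
Fix $n>\dim T_s$ and generators $u_1,\dots,u_q$ of some twist of $\cf$. We
look for $r$ in the form $\sum u_ig_i$, where the $g_i$ are forms of degree
$2n$. The conditions depend only on the reductions of the $g_i$. Let $G$ be
the affine space of such $q$--tuples over $\bar k$. It suffices to check the
conditions over the $\bar k$--points of $T_s$. Forms of degree $2n$ separate
the first order neighborhoods of any $n$ distinct points. Hence so do the
sections parametrized by $G$, at points of $X^0$.

Consider the scheme of tuples $(r,x_1,\dots,x_n)$, where $r\in G$ and the
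$x_i$ are distinct zeros of $r$ in one fiber of $\Sigma_{\bar k}$. Its
dimension is at most $\dim G-n+\dim T_s+ne$. If $r$ violates (a), the fiber of
this scheme over $r$ has dimension at least $ne$. Such $r$ therefore lie in a
constructible set of dimension at most $\dim G-n+\dim T_s<\dim G$.

Let $\Omega$ have relative dimension $e'$. Vanishing to order $2$ at $n$
distinct points of a fiber imposes $n(e'+1)$ conditions, and the points move
in a family of dimension at most $\dim T_s+ne'$. So the $r$ which violate (b)
also lie in a set of dimension less than $\dim G$.

If $k$ is infinite, we find a suitable $r$ over $k$. If $k$ is finite, we find
one over a finite extension $k'$, and let $A'$ lift $k'$. In either case we
then lift the coefficients.

For the last assertion we may assume $k$ finite. Take the product of the
conjugates of $\sum u_ig_i$ under $\operatorname{Gal}(k'/k)$. It is a
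homogeneous polynomial over $k$ in the $u_i$ and the coordinates, of positive
degree in the $u_i$. Lifting its coefficients to $A$ gives a section of a
twist of $\cf$. Each conjugate satisfies (a), and hence so does the product.
\end{proof}

When $T$ is integral, an irreducible component of $T\otimes_AA'$ is an
alteration of $T$. So the full lemma is available after an alteration.

\section{Secant sequences in families}\label{s:secant}

\subsection{Proof of Proposition \ref{prop:A}:}\label{ss:proofA}
Embed $X$ as a closed subscheme of an open set $P\subset\mathbb P^m_T$, with
$m>d$. We construct sections $r_1,\dots,r_{d+1}$ of line bundles on $X$ such
that $Z_i=Z(r_1,\dots,r_i)$ is supported in $D$ and has fibers of dimension at
most $d+1-i$. Along the way we replace $T$ by blow-ups with center in $T_s$,
and pull everything back. A test ring for the new $T$ is a test ring for the
old one, so nothing already achieved is lost.

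Apply Lemma \ref{lem:ann} with $Y=X$ and $e=d+1$. By part (c), the resulting
ideal $\fb_0$ has its zero set in $D$. Choose $N\ge1$ with
$\co_X(-ND)\subset\fb_0^{d+1}\co_X$, and let $r_1$ be the canonical section of
$\co_X(ND)$.

Suppose $r_1,\dots,r_i$ have been chosen, with $1\le i\le d$, and put
$e=d+1-i$. By Remark \ref{rmk:vertical} we may assume that the ideal of $Z_i$
in $P$ is flat over $T$. Let $\fb_i$ be given by Lemma \ref{lem:ann} for $Z_i$
and $e$. Apply Lemma \ref{lem:general}(a) with $\cf=\fb_i^e\co_X$ and
$\Sigma=(Z_i)_s\setminus Z(\fb_i)$, and let $r_{i+1}$ be the resulting
section. Both $Z(\fb_i)$ and $\Sigma\cap Z(r_{i+1})$ have fibers of dimension
less than $e$, and hence so does $Z_{i+1}$. This completes the construction.

Let $\cj$ be the product of the ideals of $Z_1,\dots,Z_{d+1}$ in $X$. Let $V$
be a test ring, $x$ a closed point of the special fiber of $X_V$, and
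$R=\co_{X_V,x}$. Let $j$ be the largest index such that $x$ lies over $Z_j$,
where $Z_0=X$. Trivializing the line bundles at $x$, we claim that
\begin{equation}\label{eq:secant}
\text{$\br=(r_1,\dots,r_j)$ is CM-secant for $R$, and $R/\br R$ is
Cohen-Macaulay.}
\end{equation}

The ring $R$ is equidimensional of dimension $d+1$. For $1\le i\le j$, the
ring $R_i=R/(r_1,\dots,r_i)$ is killed by a power of $\pi$. So its dimension
is at most $d+1-i$, and by Krull's theorem it is exactly $d+1-i$. Put $R_0=R$.
Lemma \ref{lem:ann}(a) gives $r_{i+1}\in\fa(R_i)$ for $0\le i\le\min(j,d)$.
Thus $\br$ is CM-secant. If $j\le d$, then $r_{j+1}$ is a unit lying in
$\fa(R_j)$, so $R_j$ is Cohen-Macaulay. If $j=d+1$, then $R_j$ is Artinian.
This proves \eqref{eq:secant}.

Since $\cj R=\prod_{i\le j}(r_1,\dots,r_i)$, Theorem \ref{thm:K} shows that
$\Bl_\cj(X_V)$ is Cohen-Macaulay over $\spec R$. As $x$ varies, this accounts
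for every point of its special fiber. Finally $\pi$ is a non-zero divisor on
the blow-up, so the special fiber is Cohen-Macaulay. \qed

\section{Reduced fibers}\label{s:reduced}

\subsection{A spare parameter:}
Passing from a blow-up along general parameters to a finite modification of it
is also the route to normal Macaulayfications in \cite{brodmann} and
\cite{macbrough}. The statement we need follows from Theorem \ref{thm:K}
applied to a hypersurface.

Let $V$ be a discrete valuation ring. Let $R$ be the local ring, at a closed
point of the special fiber, of a flat $V$--scheme of finite type with fibers
of pure dimension $n-1$. Let $g\in\fm\cap\fa(R)$ be such that $\pi,g$ is a
regular sequence. Let $\br=(r_1,\dots,r_j)$, with $j\ge1$, be CM-secant for
$R/gR$. Assume that $R/(g,\br)$ is Cohen-Macaulay and that $r_1$ divides a
power of $\pi$. Let $Y$ be the blow-up of $\spec R$ along
$\prod_i(r_1,\dots,r_i)$.

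\begin{lem}\label{lem:hull}
Suppose $g$ is a unit at every generic point of the special fiber of $Y$. Then
$$
\cm=\{u\in\co_Y[1/\pi]\ :\ gu\in\co_Y\}
$$
is a coherent, maximal Cohen-Macaulay $\co_Y$--module.
\end{lem}

\begin{proof}
The sheaf $\Bl_{\br}(R/gR)$ is the quotient of $\co_Y/g\co_Y$ by its
$\pi$--power torsion. So there is an exact sequence
\begin{equation}\label{eq:hull}
0\longrightarrow\cm\overset{g}{\longrightarrow}\co_Y\longrightarrow
\Bl_{\br}(R/gR)\longrightarrow0 .
\end{equation}
In particular $\cm$ is coherent. The quotient $\cm/\co_Y$ is supported in
$Z(\pi,g)$, which has codimension at least $2$ in $Y$. We will factor the
first map of \eqref{eq:hull} through a maximal Cohen-Macaulay sheaf.

Write $R=\tilde R/I$, with $\tilde R$ a local complete intersection of
dimension $n$. We can lift $\br$ to part of a system of parameters
$\tilde\br$ of $\tilde R$. Indeed, suppose $\tilde r_1,\dots,\tilde r_{i-1}$
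have been chosen. No minimal prime of the ideal they generate contains both
$I$ and a lift of $r_i$, because $R/(r_1,\dots,r_i)$ has dimension $n-i$. So
some lift of $r_i$ avoids all these primes \cite[Theorem 124]{kaplansky}.

By Auslander and Buchweitz \cite{AB} there is an exact sequence of finite
$\tilde R$--modules
$$
0\longrightarrow N\longrightarrow F\longrightarrow R\longrightarrow0,
$$
with $F$ maximal Cohen-Macaulay and $N$ of finite projective dimension. For
any $N$ of finite projective dimension and any $l\ge1$, the ideal
$\prod_{i\ge l}\Ann\Ext^i_{\tilde R}(R,\tilde R)$ kills
$\Ext^l_{\tilde R}(R,N)$. This follows by induction on the projective
dimension, using a presentation $0\to N'\to\tilde R^a\to N\to0$. For $l=1$,
local duality identifies the image of this ideal in $R$ with $\fa(R)$. Hence
$g$ kills the class of the extension above. In other words, multiplication by
$g$ on $R$ factors as $R\to F\to R$.

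Let $\tilde Y\supset Y$ be the blow-up of $\spec\tilde R$ defined by
$\tilde\br$, and put $\cf=\Bl_{\tilde\br}(F)$. By Theorem \ref{thm:K}, both
$\tilde Y$ and $\cf$ are Cohen-Macaulay. The support of $\cf$ is a union of
components of $\tilde Y$, so $\cf$ is maximal Cohen-Macaulay. By
functoriality, multiplication by $g$ on $\co_Y$ factors as
$\co_Y\to\cf\to\co_Y$. Since $\cf$ has depth at least $2$ along the support of
$\cm/\co_Y$, the first map extends to $\cm\to\cf$. The composite
$\cm\to\cf\to\co_Y$ is multiplication by $g$, because this holds after
inverting $\pi$.

Let $y$ be a closed point of $Y$, so that $\dim\co_{Y,y}=n$, and let $i<n$.
The map $g:H^i_y(\cm)\to H^i_y(\co_Y)$ is zero, since it factors through
$H^i_y(\cf)=0$. On the other hand, by Theorem \ref{thm:K} the stalk of
$\Bl_{\br}(R/gR)$ at $y$ is zero or Cohen-Macaulay of dimension $n-1$. So
\eqref{eq:hull} shows that the same map is injective. Hence $H^i_y(\cm)=0$.
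\end{proof}

\subsection{Proof of Proposition \ref{prop:B}:}
A reduced scheme of dimension at most one is Cohen-Macaulay, so we may assume
$d\ge2$. We freely replace $T$ by alterations. We may also replace $X$ by an
open neighborhood of $X_s$.

\smallskip
\emph{Step 1: the spare parameter.}
Let $\fb_0$ be as in \ref{ss:proofA}. Its zero set is the non-Cohen-Macaulay
locus of $h$, which is nowhere dense in each fiber. By Lemma
\ref{lem:general}(a) there is a section $g$ of a twist of $\fb_0^{d+1}\co_X$
which vanishes on no component of a fiber over $T_s$. These fibers are
reduced, so $g$ is a non-zero divisor on them. After shrinking $X$ around
$X_s$, the scheme $H=Z(g)$ is a relative Cartier divisor \cite[11.3.8]{ega}.
Thus $H\to T$ is flat with fibers of pure dimension $d-1$, and it is
Cohen-Macaulay outside $D$.

\smallskip
\emph{Step 2: the center.}
We run the construction of \ref{ss:proofA} for $H$, taking the sections
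$r_1,\dots,r_d$ on $X$, and we impose one more condition. Put $W_1=X_s$, and
$W_i=X_s\cap Z(r_2,\dots,r_i)$ for $i\ge2$. Let $\Omega_i\subset W_i$ be the
open set on which $h$ is smooth, $g$ does not vanish, and $W_i\to T_s$ is
smooth of relative dimension $d+1-i$. The condition is:
\begin{equation}\label{eq:star}
\text{the fibers of $W_i\setminus\Omega_i$ over $T_s$ have dimension at most
$d-i$.}
\end{equation}

For $i=1$ this holds by Step 1, since geometrically reduced fibers are
generically smooth. As before, $r_1$ is the canonical section of a large
multiple of $D$.

Suppose \eqref{eq:star} holds for some $i<d$, and put $e=d-i\ge1$. The scheme
$H\cap Z(r_1,\dots,r_i)$ is supported in $W_i\setminus\Omega_i$, so its fibers
have dimension at most $e$. Flatten its ideal, and let $\fb$ be given by Lemma
\ref{lem:ann} for this scheme and $e$. Choose $r_{i+1}$ by Lemma
\ref{lem:general}, with
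$$
\cf=\fb^e\co_X,\qquad \Sigma=W_i\setminus(\Omega_i\cup Z(\fb)),\qquad
\Omega=\Omega_i\setminus Z(\fb).
$$
Then $W_{i+1}\setminus\Omega_{i+1}$ is covered by $Z(\fb)$, by
$\Sigma\cap Z(r_{i+1})$, and by a set with finite fibers. All three have
fibers of dimension at most $e-1$. So \eqref{eq:star} holds for $i+1$.

Put $Z_i=Z(r_1,\dots,r_i)\subset X$ and $Z_0=X$, and let $\cj$ be the product
of the ideals of $Z_1,\dots,Z_d$. Fix a test ring $V$, and put
$Y=\Bl_\cj(X_V)$. The special fiber of $Y$ has pure dimension $d$.

\smallskip
\emph{Step 3: at each generic point $\xi$ of the special fiber of $Y$, that
fiber is reduced and $g$ is a unit.}
Let $x\in X_V$ be the image of $\xi$, and let $i$ be the largest index such
that $x$ lies over $Z_i$. If $i=0$, the blow-up is trivial near $x$, and the
assertion follows from Step 1.

Let $i\ge1$. Near $x$, we obtain $Y$ by blowing up the ideals
$(r_1,\dots,r_l)$ for $l=2,\dots,i$ in turn. At each stage the ideal is
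locally generated by two elements. So the fiber of $Y$ over $x$ has dimension
at most $i-1$, and the closure of $x$ has dimension at least $d+1-i$. By
\eqref{eq:star}, $x$ lies over $\Omega_i$. In particular $g$ is a unit at $x$.

Moreover $X_V$ is smooth over $V$ at $x$, and $(r_2,\dots,r_i)$ defines a
smooth map from a neighborhood of $x$ to $\spec V[t_2,\dots,t_i]$. Since $r_1$
vanishes only on the special fiber, it is a unit multiple of some $\pi^a$ near
$x$. Hence, near $\xi$, the scheme $Y$ is smooth over the blow-up of
$V[t_2,\dots,t_i]$ along $\prod_l(\pi^a,t_2,\dots,t_l)$.

This last blow-up is covered by affine spaces over rings
$V[z_1,\dots,z_c]/(z_1\cdots z_c-\pi^a)$. To see this, start with $c=1$, and
suppose inductively that $(\pi^a,t_2,\dots,t_{l-1})=(z_c)$ on such a chart,
with $t_l,\dots,t_i$ among the free coordinates. The two charts of the blow-up
of $(z_c,t_l)$ are given by $t_l=z_cw$ and by $z_c=wt_l$. Both are again of
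the stated form. All these charts have reduced special fiber, which proves the
assertion.

\smallskip
\emph{Step 4: conclusion.}
Let $x$ be a closed point of the special fiber of $X_V$. Put $R=\co_{X_V,x}$,
and restrict $Y$ and $Y^\dagger$ to $\spec R$. Let $j$ be the largest index
such that $x$ lies over $Z_j$. We claim that there is a maximal Cohen-Macaulay
sheaf $\cm$, with $\co_Y\subset\cm\subset\co_Y[1/\pi]$, which equals $\co_Y$
at the generic points of the special fiber.

Suppose first that $j=0$, or that $g$ is a unit at $x$. Then $R$ is
Cohen-Macaulay, by the hypothesis on $D$ or because $g\in\fa(R)$. By
\eqref{eq:star}, $r_1,\dots,r_j$ is part of a system of parameters. So
$\cm=\co_Y$ will do, by Theorem \ref{thm:K}. In the remaining case,
\eqref{eq:secant} applied to $H$ shows that $r_1,\dots,r_j$ is CM-secant for
$R/gR$, with Cohen-Macaulay quotient. By Step 3, Lemma \ref{lem:hull} applies
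and provides $\cm$.

Let $\ca\subset\co_Y[1/\pi]$ be the direct image of $\co_{Y^\dagger}$. By Step
3, the local rings of $Y$ at the generic points of its special fiber are
discrete valuation rings, so $\ca=\co_Y$ at those points. Hence
$\ca=\co_Y=\cm$ outside a closed, nowhere dense subset $C$ of the special
fiber. The special fiber of $Y^\dagger$ is reduced, and its generic points lie
over those of the special fiber of $Y$. So $\ca$ has depth at least $2$ along
$C$. The same is true of $\cm$. Both sheaves are therefore the direct image of
$\co_{Y\setminus C}$, and $\ca=\cm$. Thus $Y^\dagger$ is Cohen-Macaulay over
$\spec R$, and so is its special fiber. \qed

\section{The Gorenstein case}

We now use the classical fact that a canonical ideal defines a Gorenstein
divisor. Precisely, let $R$ be a Cohen-Macaulay, generically Gorenstein local
ring, and let $I$ be a proper ideal isomorphic to the canonical module. Then
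$I$ has height one and $R/I$ is Gorenstein \cite[3.3.18]{BH}. The base change
theorem for $\omega_f$ allows us to apply this in families.

\subsection{Proof of Theorem \ref{thm:C}:}
Let $A$ be the given local domain or the ground field. In the second case we
use Chow's lemma to make $S$ quasi-projective. We will replace $S$ by
alterations, and $S^\circ$ by its inverse image, without changing notation.
So $S$ remains quasi-projective over $A$, and it is projective over $A$ in the
first case.

Replace $X$ by the closure of its generic fiber. Extend the invertible
dualizing sheaf of $f^{-1}(S^\circ)\to S^\circ$ to a coherent sheaf on $X$.
Blowing up its first Fitting ideal, we may assume that it extends to an
invertible sheaf $\cl$. By Theorem \ref{thm:B} we may also assume that $f$ is
reduced Cohen-Macaulay. After a further blow-up of $S$, the complement of
$S^\circ$ is the support of an effective Cartier divisor $E$. Over $S^\circ$
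all these operations are base changes. As in the proof of Theorem \ref{thm:B},
we may assume that the fibers have pure dimension $d$. If $d=0$, then $f$ is
\'etale and we are done. So let $d\ge1$.

The sheaf $\omega_f$ is flat over $S$ and commutes with base change
\cite{conrad}, \cite{sastry}. For large $N$, its identification with $\cl$
over $S^\circ$ extends to a map $\omega_f\to\cl(Nf^*E)$, which is injective by
flatness. So
$$
\fc=\omega_f\otimes\cl^{-1}(-Nf^*E)
$$
is an ideal of $\co_X$, and it is the unit ideal over $S^\circ$.

The sheaf $\mathcal Hom(\fc,\co_X)$ is invertible on the smooth locus of $f$,
which is dense in every fiber. By Lemma \ref{lem:general}(a), after an
alteration there is a map $b:\fc\to L^\nu$ which is surjective at the generic
points of all fibers over the closed fiber of $S\to\spec A$. The same then
holds for all fibers of $f$. This is trivial when $A$ is a field. Otherwise it
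follows from properness and the semicontinuity of fiber dimension, applied to
the support of the cokernel of $b$.

Let $p:\Pi\to X$ be the bundle of invertible quotients of $\co_X\oplus L^\nu$.
The inclusion $\fc\subset\co_X$ and the map $b$ give
$p^*\fc\to\co_\Pi\oplus p^*L^\nu\to\co_\Pi(1)$, and hence a map
$$
\varphi:p^*\fc\otimes\co_\Pi(-1)\longrightarrow\co_\Pi .
$$
Let $X'\subset\Pi$ be the subscheme defined by the image of $\varphi$. Over
the open set where $\fc\to\co_X\oplus L^\nu$ is the inclusion of a line
subbundle, $X'$ is a section of $p$. This open set contains $f^{-1}(S^\circ)$
and the generic points of every fiber. In particular $X'\to X$ is projective,
and it is an isomorphism over $S^\circ$.

Let $y$ be a non-generic point of $S$, and let $V$ be centered at $y$ as in
Remark \ref{rmk:dvr}. The scheme $\Pi_V$ is Cohen-Macaulay and generically
Gorenstein. By base change for $\omega_f$, the source of $\varphi_V$ is
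locally a canonical module of $\Pi_V$. The map $\varphi_V$ is injective, since
its source is $V$--flat and it is injective on the generic fiber. Therefore
$X'_V$ is Gorenstein, of pure codimension one in $\Pi_V$.

Now $X'_V$ contains no component of the special fiber of $\Pi_V$, because it
is a section of $p$ over the generic points of the special fiber of $X_V$. So
$\pi$ is a non-zero divisor on $X'_V$. It follows that $X'_y$ is Gorenstein,
and that $\varphi$ is injective on the fiber over $y$. Both statements also
hold for $y=\eta$. Since $\varphi$ is injective on every fiber, its cokernel
$\co_{X'}$ is flat over $S$ \cite[11.3.7]{ega}. \qed

\end{document}
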